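\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}

\title{A Nearly Quadratic Lower Bound for\\ Local Computation of MIS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A local computation algorithm (LCA) for maximal independent set (MIS) decides whether a given vertex belongs to one fixed MIS by probing a small part of the graph. Ghaffari (2022) gave an LCA that makes $\mathrm{poly}(\Delta)\log n$ probes on graphs of maximum degree $\Delta$, and asked whether the dependence on $\Delta$ can be made linear or quadratic. We show that it cannot be linear: every LCA for MIS needs $\Omega(\Delta^2/\log\Delta)$ probes. We also show that every LCA for maximal matching needs $\Omega(\Delta^{3/2}/\log\Delta)$ probes.

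Both bounds hold for adaptive randomized algorithms, already on graphs with $\mathrm{poly}(\Delta)$ vertices. To our knowledge, they are the first bounds superlinear in $\Delta$ for such algorithms. They follow from a single counting theorem, which limits the number of small input changes to which a locally computed maximal matching can adapt.
\end{abstract}

\section{Introduction}

A \emph{maximal independent set} (MIS) of a graph $G$ is a set of pairwise non-adjacent vertices that contains a neighbor of every other vertex. A \emph{maximal matching} is an MIS of the line graph of $G$. One greedy pass finds either object. Nguyen and Onak~\cite{NO} began the study of how much of $G$ must be read to learn the status of a single vertex, subject to all answers describing the same solution. Their algorithm orders the vertices at random and evaluates the greedy rule recursively. Yoshida, Yamamoto, and Ito~\cite{YYI} proved that a pruned form of this recursion makes at most $\Delta/2$ expected calls from a random vertex, where $\Delta$ is the maximum degree. Dalirrooyfard, Makarychev, and Mitrovi\'c~\cite{DMM} recently gave a short supermartingale proof of that bound. Each call reads an adjacency list, so an average query costs $O(\Delta^2)$ probes.

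The model of \emph{local computation algorithms} (LCAs)~\cite{RTVX,ARVX} asks for a bound on all queries. An LCA knows $n$ and $\Delta$, and accesses a graph on $\{1,\dots,n\}$ through \emph{probes}. A probe returns the degree of a vertex or a chosen entry of its adjacency list. We also allow \emph{pair probes}, which test whether two vertices are adjacent. Probes are chosen adaptively and may involve any vertices. Given a \emph{query}, which is a vertex for MIS and an edge for matching, the LCA answers yes or no. Queries share an unlimited random string, but no memory is kept between them. The LCA \emph{succeeds} on $G$ if the queries answered yes form a valid solution. Its complexity is the largest number of probes made for one query.\footnote{An algorithm whose probe bound holds only with high probability can be stopped when it reaches the bound. A matching LCA that returns the partner of a given vertex can answer edge queries at the same cost. Our lower bounds therefore cover both variants.}

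After a long line of work, Ghaffari~\cite{Gha} obtained LCAs for MIS and maximal matching with $\mathrm{poly}(\Delta)\log n$ probes. The exponent is large, and he asked whether a linear or quadratic dependence on $\Delta$ is possible. A linear dependence is possible if maximality is relaxed: Kapralov, Mitrovi\'c, Norouzi-Fard, and Tardos~\cite{KMNT} compute a constant-factor approximate matching with $O(\Delta\log n)$ probes.

Known lower bounds left room for the same complexity with maximality. The argument of Parnas and Ron~\cite{PR} gives $\Omega(\Delta)$. Feige, Patt-Shamir, and Vardi~\cite{FPV} give a bound of $\Omega(\sqrt n)$ for maximal matching when degrees are unrestricted. The superlinear bounds of Behnezhad, Roghani, and Rubinstein~\cite{BRR1,BRR2} concern approximation ratios above $2/3$, which a maximal matching need not achieve. The superpolynomial bound of Azarmehr, Behnezhad, Ghafari, and Sudan~\cite{ABGS} applies only to non-adaptive LCAs. Finally, the greedy recursion can make $\Omega(\Delta^{2-\varepsilon})$ expected calls from a worst-case starting point~\cite{KMNT} (on trees it makes $\mathrm{poly}(\Delta)$~\cite{DMMR}), but this says nothing about other algorithms.

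\subsection{Our contribution}

We prove that no LCA for either problem has a linear dependence on $\Delta$.

\begin{theorem}\label{thm:mis}
Let $\Delta$ be sufficiently large and let $n\ge\Delta^{170}$. For every LCA for MIS that makes at most $10^{-6}\Delta^2/\ln\Delta$ probes per query, there is an $n$-vertex graph of maximum degree at most $\Delta$ on which it succeeds with probability at most $1/\Delta$.
\end{theorem}

\begin{theorem}\label{thm:mm}
The same holds for every LCA for maximal matching that makes at most $10^{-6}\Delta^{3/2}/\ln\Delta$ probes per query.
\end{theorem}

Taking $n=\Delta^{170}$ gives the following.

\begin{corollary}
Fix $\varepsilon>0$. No LCA with constant success probability computes an MIS with $O(\Delta^{2-\varepsilon})\,n^{o(1)}$ probes, or a maximal matching with $O(\Delta^{3/2-\varepsilon})\,n^{o(1)}$ probes. In particular, $\Delta\cdot\mathrm{polylog}(n)$ probes suffice for neither problem.
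\end{corollary}

Thus, up to a logarithmic factor, the worst query of any MIS algorithm costs at least the $\Delta^2$ probes that \cite{YYI,DMM} allow for an average query. Our theorems concern the worst query only. They do not bound the expected cost of a query, and they leave open whether the exponents $2$ and $3/2$ can be attained. We have not optimized the constants.

The proof starts from a maximal matching in a random $d$-regular graph on $h$ vertices, where $d=\Theta(\Delta)$. The unmatched vertices, which we call \emph{holes}, are independent, so there are only $O(h\log d/d)$ of them. Suppose that a \emph{switch} of two input edges makes the algorithm drop a matched edge. The change spreads along an alternating path. This path cannot close up, because a local algorithm cannot find cycles in a random graph. Hence it ends by filling a hole or creating one. We show that, with $q$ probes per query, a given vertex can be the end of the path for only $O(q)$ switches. This limits the number of switches that fill old holes. New holes are limited as well, since two switches that create adjacent holes must notice each other. Altogether, the algorithm can cope with $O(qh\log d/d)$ switches that alter disjoint list entries. We then exhibit $\Omega(hd)$ such switches for MIS and $\Omega(h\sqrt d)$ for maximal matching.

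Several ingredients are borrowed. Varma and Yoshida~\cite{VY} derived LCA lower bounds from the sensitivity of the output to an edge change. The scarcity of unmatched vertices is used in distributed lower bounds~\cite{KS,BDO}. Independent sets in random lifts were studied by Amit, Linial, and Matou\v{s}ek~\cite{ALM}, and the difficulty of finding cycles in a random graph was exploited by Goldreich and Ron~\cite{GR}. Degree-preserving switches are a standard device. The new parts are the counting theorem of Section~\ref{sec:count} and the two families of switches.

\paragraph{Notation.}
Throughout, $d$ is a sufficiently large integer with $d\le\Delta\le2d$, and
\[
m=d^{17},\qquad h=(d+1)m,\qquad z=64\,m\ln d .
\]
Note that $z\le h/2$. All constants hidden by $O(\cdot)$ are absolute. An input graph includes the order of its adjacency lists.

\section{Reducing to Deterministic Algorithms using Disjoint Copies}

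We want to choose switches after seeing the solution that the algorithm computes, although the input must be independent of the random string. This section shows that we may do so at the price of a polynomial increase in $n$.

\begin{definition}[Test]
A \emph{test} consists of a random \emph{base graph} $B$ on a fixed set of at most $d^{22}$ vertices and, for each value of $B$, a set of at most $d^{140}$ \emph{variants}. The variants include $B$, have the same vertex set, and have maximum degree at most $\Delta$. The test \emph{defeats $q$ probes} if, for every deterministic algorithm with at most $q$ probes per query, with probability $1-O(d^{-2})$ over $B$ there is a variant on which the algorithm fails.
\end{definition}

\begin{claim}\label{cl:copies}
For either problem, suppose that a test defeats $q\le d^2$ probes, and let $n\ge d^{168}$. Then every LCA with at most $q$ probes per query succeeds with probability $O(d^{-2})$ on some $n$-vertex graph of maximum degree at most $\Delta$.
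\end{claim}

\begin{proof}
Take $R=d^{146}$ disjoint blocks containing independent base graphs, and pad with isolated vertices. Independently \emph{activate} each block with probability $d^{-5}$, and replace each active block by a uniformly random variant. It suffices to bound the success probability on this input for every fixed random string.

Call block $j$ \emph{vulnerable} if it has a variant on which the answers inside block $j$ are invalid when all other blocks contain their base graphs. Once the other base graphs are fixed, the LCA acts on block $j$ as a deterministic algorithm. So each block is vulnerable with probability $1-O(d^{-2})$. By Markov's inequality, at least $R/2$ blocks are vulnerable with probability $1-O(d^{-2})$. Fix base graphs with this property.

For each vulnerable block $j$, fix a failing variant. At most $2\Delta$ answers witness the failure: two conflicting yes answers, or the no answers of a query and all queries adjacent to it. The corresponding runs probe a set $X_j$ of at most $8d^3$ other blocks.

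Let $E_j$ be the event that block $j$ is active and receives its failing variant. These events are independent and have probability at least $d^{-145}$ each. Hence one of them occurs, except with probability $e^{-d/2}$. Condition on $j$ being the first index for which $E_j$ occurs. Every other block is still active with probability at most $d^{-5}$. So with probability at least $1-8d^{-2}$, no block of $X_j$ is active. In that case the witnessing runs are unchanged and the LCA fails.
\end{proof}

\section{Two Properties of Random Lifts}

A \emph{lift} $H$ has vertex set $U=U_0\cup\dots\cup U_d$, where the \emph{fibers} $U_i$ are disjoint and have size $m$. Its edges form a perfect matching between every two fibers. Thus $H$ is simple and $d$-regular, with $h$ vertices. In a \emph{random lift}, these matchings are uniform and independent. We call the vertices of a lift \emph{points}, to distinguish them from the vertices of its line graph.

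A lift is \emph{dense} if every $S\subseteq U$ spans at least $|S|(|S|-z)/(8m)$ edges. In a dense lift, an independent set has at most $z$ points, and so a maximal matching has at least $h/4$ edges.

\begin{claim}\label{cl:dense}
A random lift is dense with probability at least $1-d^{-10}$.
\end{claim}

\begin{proof}
Only sets $S$ of size $\sigma>z$ matter. Let $\sigma_i=|S\cap U_i|\le m$. The number of edges in $S$ is a sum of independent hypergeometric variables, with total mean
\[
\mu=\sum_{i<j}\frac{\sigma_i\sigma_j}{m}\ge\frac{\sigma^2-m\sigma}{2m}\ge\frac{\sigma^2}{4m}.
\]
The moment generating function of a hypergeometric variable is at most that of the corresponding binomial variable~\cite[Theorem 4]{Hoe}. The Chernoff bound therefore applies, and $S$ spans fewer than $\sigma^2/(8m)$ edges with probability at most $e^{-\mu/8}\le d^{-2\sigma}$. There are at most $(eh/\sigma)^\sigma\le d^\sigma$ sets of size $\sigma$, and $\sum_{\sigma>z}d^{-\sigma}\le d^{-10}$.
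\end{proof}

A \emph{lookup} specifies a point and another fiber of its lift. It returns the neighbor of the point in that fiber, and thereby \emph{reveals} an edge. A lookup is a \emph{collision} if it reveals a new edge and returns a point of a previously revealed edge. Only a collision can close a cycle of revealed edges or merge two components of revealed edges.

\begin{claim}\label{cl:collision}
An adaptive procedure that makes at most $d^6$ lookups in a disjoint union of independent random lifts has a collision with probability at most $2d^{-5}$.
\end{claim}

\begin{proof}
Let $t=d^6$. Given the past, a lookup that reveals a new edge returns a uniform point from a set of at least $m-t$ points of one fiber. At most $t$ of those lie on revealed edges. The total probability is at most $t^2/(m-t)\le2d^{-5}$.
\end{proof}

\section{Bounding the Number of Switches}\label{sec:count}

We now isolate what the two lower bounds have in common. A \emph{hole} of an edge set $I\subseteq E(H)$ is a point that lies on no edge of $I$. In the next definition, $I_Y$ stands for the output of an algorithm after the switches in $Y$ are applied to its input. The set $P(s)$ consists of the two points at which the switch $s$ may disturb the matching constraints. We write $Y+s$ for $Y\cup\{s\}$ and $I_s$ for $I_{\{s\}}$.

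\begin{definition}[Repair system]\label{def:system}
A \emph{repair system} on a lift $H$ has a finite set $\cS$ of \emph{switches}, a reflexive and symmetric \emph{clash} relation on $\cS$, and a pair of points $P(s)$ for each $s\in\cS$. A set $Y\subseteq\cS$ is \emph{admissible} if $|Y|\le3$ and no two distinct members clash. Each admissible $Y$ is assigned a set $I_Y\subseteq E(H)$. Let $P(Y)=\bigcup_{s\in Y}P(s)$ and $D_s=I_\emptyset\mathbin{\triangle}I_s$.

We say that $s$ \emph{flips} a point $u$ \emph{over} $Y$ if $Y+s$ is admissible, $u\notin P(Y+s)$, and $u$ is a hole of exactly one of $I_Y$ and $I_{Y+s}$. The system has \emph{budget} $Q\ge1$ if the following hold.
\begin{itemize}
\item[(R1)] Each point lies in $P(s)$ for at most $Q$ switches $s$, and each switch clashes with at most $Q$ switches.
\item[(R2)] For admissible $Y$, each point outside $P(Y)$ lies on at most one edge of $I_Y$, and no two holes of $I_Y$ outside $P(Y)$ are adjacent in $H$.
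\item[(R3)] For each edge $e$ and admissible $Y$, there is a set $W(e,Y)$ of at most $Q$ switches with this property: if $s\notin W(e,Y)$ and $Y+s$ is admissible, then $e\in I_{Y+s}$ if and only if $e\in I_Y$.
\item[(R4)] For each switch $s$, either $|D_s|>d^2$ or $s$ flips some point over $\emptyset$.
\end{itemize}
\end{definition}

Our main technical statement is the following.

\begin{theorem}\label{thm:count}
A repair system with budget $Q$ on a dense lift has at most $800\,Qm\ln d$ switches.
\end{theorem}

Whether a point is a hole depends on $d$ edges, so (R3) alone shows that at most $dQ$ switches flip it. We first remove the factor $d$, using the fact that these edges exclude each other.

\begin{claim}\label{cl:flip}
If $|Y|\le1$, then each point $u$ is flipped over $Y$ by at most $4Q$ switches.
\end{claim}

\begin{proof}
Let $S$ be the set of switches that flip $u$ over $Y$. If $u$ lies on an edge $e\in I_Y$, then $S\subseteq W(e,Y)$ and we are done.

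Otherwise, each $s\in S$ has an edge $e_s\in I_{Y+s}$ at $u$. Since $e_s\notin I_Y$, we have $s\in W(e_s,Y)$. So any one edge equals $e_s$ for at most $Q$ switches. Every two distinct $s,s'\in S$ satisfy one of the following:
\begin{itemize}
\item $s$ and $s'$ clash;
\item $e_s=e_{s'}$;
\item $s'\in W(e_s,Y+s)$ or $s\in W(e_{s'},Y+s')$.
\end{itemize}
Indeed, if none holds, then $Y'=Y+s+s'$ is admissible and, by (R3), $I_{Y'}$ contains the distinct edges $e_s$ and $e_{s'}$. Since $u\notin P(Y')$, this contradicts (R2).

The first two cases cover at most $|S|(Q-1)/2$ unordered pairs each, and the third covers at most $|S|Q$. Hence $|S|(|S|-1)/2\le|S|(2Q-1)$, which gives $|S|\le4Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Call $s$ \emph{long} if $|D_s|>d^2$. For every other switch $s$, use (R4) to choose a point $u(s)$ that it flips over $\emptyset$. We count three kinds of switches.

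\paragraph{Long switches.}
By (R3), each of the $hd/2$ edges of $H$ belongs to $D_s$ for at most $Q$ switches. So there are at most $(hd/2)Q/d^2\le Qm$ long switches.

\paragraph{Switches that fill a hole.}
By (R2), the holes of $I_\emptyset$ are independent, so there are at most $z$ of them. By Claim~\ref{cl:flip}, $u(s)$ is such a hole for at most $4Qz$ switches.

\paragraph{Switches that create a hole.}
Let $\cS'$ be the set of remaining switches and let $T=|\cS'|$. For $s\in\cS'$, the point $u(s)$ is a hole of $I_s$ and lies outside $P(s)$. We show that $T<8Qz$. Suppose otherwise, and let $A$ be the number of unordered pairs $\{s,s'\}\subseteq\cS'$ such that $u(s)$ and $u(s')$ are adjacent in $H$.

For a lower bound on $A$, let $n_u\le4Q$ be the number of $s\in\cS'$ with $u(s)=u$. Form a random set by including each point $u$ independently with probability $n_u/(4Q)$. Its expected size is $\sigma=T/(4Q)\ge2z$, and it spans $A/(4Q)^2$ edges in expectation. By density and Jensen's inequality,
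\[
\frac{A}{(4Q)^2}\ge\frac{\sigma(\sigma-z)}{8m}\ge\frac{\sigma^2}{16m},
\qquad\text{that is,}\qquad A\ge\frac{T^2}{16m}.
\]

For an upper bound, we claim that every pair counted by $A$ satisfies one of the following, possibly after exchanging $s$ and $s'$:
\begin{itemize}
\item $s$ and $s'$ clash;
\item $u(s)\in P(s')$;
\item $s'$ flips $u(s)$ over $\{s\}$.
\end{itemize}
If none holds in either order, then $u(s)$ and $u(s')$ are adjacent holes of $I_{\{s,s'\}}$ outside $P(\{s,s'\})$, contrary to (R2). For fixed $s$, the three cases allow at most $Q$, $Q$, and $4Q$ choices of $s'$, by (R1) and Claim~\ref{cl:flip}. Thus $A\le6QT$. The two bounds give $T\le96\,Qm<8Qz$, a contradiction.

Adding the three counts, we obtain $|\cS|\le Qm+12Qz\le800\,Qm\ln d$.
\end{proof}

We will verify (R4) as follows. For an edge set $D$ and a pair of points $P$, call $(D,P)$ \emph{tangled} if some connected component of $D$ meets $P$, has at most $d^2$ edges, and contains a cycle or both points of $P$.

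\begin{observation}\label{obs:tangled}
Assume (R2). If $D_s$ has an edge at a point of $P(s)$ and $(D_s,P(s))$ is not tangled, then $s$ satisfies (R4).
\end{observation}

\begin{proof}
If $|D_s|\le d^2$, the component of that edge is a tree containing only one point of $P(s)$. It therefore has a leaf $u\notin P(s)$. Each of $I_\emptyset$ and $I_s$ has at most one edge at $u$. Since $u$ has degree one in $D_s$, exactly one of them has such an edge.
\end{proof}

\begin{remark}\label{rem:search}
Suppose that membership of an edge in $D$ can be decided with $O(d^2)$ lookups. Search $D$ from each point of $P$, testing all $d$ edges at every point reached, and abandon a search once it has found more than $d^2$ edges of $D$. This takes $O(d^5)$ lookups. It reveals every component of $D$ that meets $P$ and has at most $d^2$ edges.
\end{remark}

\section{Switches for Maximal Independent Set}

Let $H$ be a random lift. The base graph is its line graph $L$, which is $(2d-2)$-regular and has $N=hd/2\le d^{19}$ vertices. An edge between $U_i$ and $U_j$, with $i<j$, is named by its endpoint in $U_i$ together with $j$. The set of names does not depend on $H$. The adjacency list of this edge contains the other edges at its endpoint in $U_i$ and then those at its endpoint in $U_j$, each group ordered by the fiber of the other endpoint. A probe to $L$ can be answered with two lookups.

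Consider a triple $s=(v,w,i)$, where $v,w$ are vertices of $L$ and $1\le i\le2d-2$. Let $x$ and $y$ be the $i$-th neighbors of $v$ and $w$, respectively. We call $s$ a \emph{switch} if its four \emph{vertices} $v,x,w,y$ are distinct and neither $vw$ nor $xy$ is an edge of $L$. Applying $s$ replaces the edges $vx,wy$ by $vw,xy$, overwriting one entry in each of the four lists. Let $P(s)$ consist of the common point of $v$ and $x$ and the common point of $w$ and $y$. These points differ, since $v$ and $w$ are disjoint edges of $H$.

The variants are the graphs $L_Y$ obtained by applying a set $Y$ of at most three switches with pairwise disjoint vertex sets. They are simple and $(2d-2)$-regular, and there are fewer than $d^{140}$ of them.

\begin{theorem}\label{thm:mistest}
For MIS, this test defeats $q=\lfloor10^{-5}d^2/\ln d\rfloor$ probes.
\end{theorem}

Theorem~\ref{thm:mis} follows from this theorem and Claim~\ref{cl:copies}, with $d=\lfloor\Delta/2\rfloor+1$.

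\begin{proof}[Proof of Theorem~\ref{thm:mistest}]
Fix a deterministic algorithm. Let $I_Y\subseteq E(H)$ be the set of vertices for which it answers yes on $L_Y$, and let $D_s=I_\emptyset\mathbin{\triangle}I_s$. Call a switch $s$ tangled if $(D_s,P(s))$ is tangled.

\paragraph{Few switches are tangled.}
Fix a triple $s=(v,w,i)$ and consider the following procedure on the random lift. It first reveals the edges $v$ and $w$. It then reads the lists of $v,x,w,y$, and stops if $s$ is not a switch. Finally, it performs the search of Remark~\ref{rem:search}, deciding membership in $D_s$ by running the algorithm on $L$ and on $L_{\{s\}}$. In total it makes at most $d^6$ lookups.

If $s$ is a tangled switch, the procedure reveals a cycle or connects the disjoint edges $v$ and $w$. Either outcome requires a collision. By Claim~\ref{cl:collision}, the expected number of tangled switches is at most $N^2\cdot2d\cdot2d^{-5}=h^2/d^2$. Hence, with probability $1-O(d^{-2})$, the lift is dense and at most $h^2/200$ switches are tangled. Fix such a lift, and suppose for a contradiction that the algorithm succeeds on every variant. Then $I_\emptyset$ is a maximal matching of $H$, so $|I_\emptyset|\ge h/4$.

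\paragraph{Choosing the switches.}
Say that $(v,w,i)$ \emph{uses} the entries $(v,i)$ and $(w,i)$ and the pair $\{v,w\}$. Let $\cS$ be an inclusion-maximal set of untangled switches with $v,w\in I_\emptyset$ in which no entry and no pair is used twice.

Fix $i$, and let $F_i$ be the set of $v\in I_\emptyset$ for which $(v,i)$ is unused. By maximality, for all $v,w\in F_i$, the triple $(v,w,i)$ is not a switch, or it is tangled, or the pair $\{v,w\}$ is used. In the first case, $v$ and $w$ are within distance three in $L$, which holds for at most $2N(2d)^3=8hd^4$ ordered pairs. The third case holds for at most $hd$ ordered pairs. Therefore
\[
|F_i|^2\le8hd^4+h^2/200+hd\le h^2/100 .
\]
At least $(h/4-h/10)/2\ge h/16$ switches of $\cS$ thus have position $i$. Summing over $i$,
\begin{equation}\label{eq:mis}
|\cS|\ge(2d-2)h/16\ge d^2m/16 .
\end{equation}

A vertex in $I_\emptyset$ belongs to at most $2d-2$ switches of $\cS$. A vertex outside $I_\emptyset$ belongs to at most two: it has at most two neighbors in $I_\emptyset$, and each entry of their lists is used at most once. Since no pair is used twice, any two distinct vertices lie together in at most two switches of $\cS$.

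\paragraph{The repair system.}
Let two switches clash if they share a vertex. We check that this gives a repair system with budget $Q=2q\ge4d$.

For (R1), a switch clashes with at most $2(2d-2)+4=4d$ switches. A point lies in $P(s)$ only if its edge in $I_\emptyset$ is a vertex of $s$, which holds for at most $2d-2$ switches.

For (R2), two edges of $H$ at a point outside $P(Y)$ remain adjacent in $L_Y$, so at most one of them is in $I_Y$. Now let $e$ be an edge of $H$ with both endpoints outside $P(Y)$. Every vertex of a switch $s$ contains a point of $P(s)$, so $e$ belongs to no switch of $Y$. Hence $e$ has the same neighbors in $L_Y$ as in $L$. If both its endpoints were holes, $e$ could be added to $I_Y$, contradicting maximality.

For (R3), applying a switch changes the answers to four list probes and four pair probes only. Each of them concerns two vertices of the switch; for a list probe, these are the owner of the list and the neighbor listed in $L$. So each probe is changed by at most two switches of $\cS$. Let $W(e,Y)$ be the set of switches that change a probe made in the run for $e$ on $L_Y$. It has at most $2q$ members. Any other switch $s$ with $Y+s$ admissible leaves that run as it is.

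For (R4), the vertices $v,w\in I_\emptyset$ are adjacent in $L_{\{s\}}$, so one of them belongs to $D_s$. It contains a point of $P(s)$, and Observation~\ref{obs:tangled} applies.

Theorem~\ref{thm:count} and \eqref{eq:mis} now give $d^2m/16\le1600\,qm\ln d$. Thus $q\ge d^2/(25600\ln d)$, contrary to the choice of $q$.
\end{proof}

\section{Switches for Maximal Matching}

A new edge between two members of an independent set forces the solution to change. A new edge between two matched vertices does not, so matching needs a different source of switches. We use the fact that an algorithm cannot distinguish a planted edge from an original one, and must therefore match about a $1/d$ fraction of planted edges.

The base graph $B$ is a disjoint union of $d^3$ independent random lifts. Its $d^3h\le d^{22}$ points receive their names through a uniformly random bijection. Independently, each point orders its adjacency list by a uniformly random permutation of the $d$ other fibers of its lift.

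A \emph{dart} is an ordered pair of adjacent points, and $\Lambda=d^4h$ is the number of darts. A \emph{switch} is now an ordered pair $s=((b,c),(a,f))$ of darts in different lifts. Applying it replaces the edges $bc,af$ by $ab,cf$, overwriting one entry in each of the four lists. We call $ab$ the \emph{planted edge} and set $P(s)=\{b,c\}$. The variants are the graphs $B_Y$ obtained by applying a set $Y$ of at most three switches, no two of which share a point. They are simple and $d$-regular, and there are at most $(\Lambda^2+1)^3\le d^{140}$ of them.

\begin{theorem}\label{thm:mmtest}
For maximal matching, this test defeats $q=\lfloor10^{-5}d^{3/2}/\ln d\rfloor$ probes.
\end{theorem}

Theorem~\ref{thm:mm} follows from this theorem and Claim~\ref{cl:copies}, with $d=\Delta$.

Fix a deterministic algorithm with $q$ probes, and let $M_Y$ be the set of edges of $B_Y$ for which it answers yes. A switch $s$ is \emph{accepted} if its planted edge lies in $M_{\{s\}}$. Let $\alpha$ be the fraction of edges of $B$ that lie in $M_\emptyset$, and let $\beta$ be the fraction of switches that are accepted. Both are functions of $B$.

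\begin{claim}\label{cl:planted}
With probability $1-O(d^{-3})$, we have $|\alpha-\beta|\le1/(4d)$.
\end{claim}

\begin{proof}
A \emph{real sample} is a uniformly random dart, whose edge we query on $B$. A \emph{planted sample} is a uniformly random switch $s$, whose planted edge we query on $B_{\{s\}}$. Draw two samples, independently given $B$. The probability that both queries are answered yes is $\E[\alpha^2]$, $\E[\alpha\beta]$, or $\E[\beta^2]$, according to whether zero, one, or two samples are planted. We show that all three are within $O(d^{-5})$ of one number $p$. Then $\E[(\alpha-\beta)^2]=O(d^{-5})$, and Markov's inequality proves the claim.

\paragraph{Running both queries on one graph.}
Each point of one sample is uniform and independent of the other sample and its run. So, except with probability $O(q/m)$, the samples share no point and neither run probes a point of the other sample. We may therefore perform both runs on the graph in which all planted samples are applied.

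Simulate a pair probe by reading a whole list, and omit degree probes, whose answer is always $d$. The two runs then make at most $2qd$ list probes. We also record the positions of each queried edge, and of each edge found by a probe, in the lists of both endpoints. These entries are \emph{known}.

Define $p$ as the probability of two yes answers in the following \emph{ideal experiment}. The endpoints of the two queries have distinct uniform names, and the queried edges have independent uniform positions. A probe of a known entry gets the recorded answer. A probe of any other entry returns a uniform name among those that have not yet occurred, and the new edge gets a uniform position in the list of that name. This experiment does not depend on the types of the samples.

\paragraph{Coupling with the ideal experiment.}
Generate the actual input lazily. Draw each sampled dart as a point and a fiber, and make one lookup for it. Call the points $c,f$ of a planted sample \emph{hidden}. Assign names and positions to the endpoints of the queried edges; they are distributed as in the ideal experiment. When a probe uses a name that has not yet occurred, assign it to a uniform unnamed point. When a probe reads an unknown entry, assign that entry a uniform fiber not yet used in its list, and make the lookup.

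Stop if the samples overlap, a lookup is a collision, or a hidden point receives a name. By Claim~\ref{cl:collision}, this has probability at most $2d^{-5}+O(qd/m)=O(d^{-5})$. Until then, every revealed edge at a named point corresponds to a known entry of that point. So a probe of an unknown entry reveals a new edge of $B$, which no sample has removed. As the lookup is not a collision, it returns a point with no name and no known entries. Its name and the position of the edge in its list are then uniform, exactly as in the ideal experiment. The two experiments can thus be coupled to agree unless we stop.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mmtest}]
For a switch $s=((b,c),(a,f))$, let $D_s$ consist of the edges of $M_\emptyset\mathbin{\triangle}M_{\{s\}}$ that belong to the lift containing $bc$. Call $s$ tangled if $bc\notin M_\emptyset$ and $(D_s,P(s))$ is tangled.

\paragraph{Few switches are tangled.}
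Fix the names and the fiber permutations, so that a probe costs at most one lookup. Draw a uniform switch, reveal its two darts, and perform the search of Remark~\ref{rem:search}. If the switch is tangled, then $bc\notin D_s$, so the revealed part of $D_s\cup\{bc\}$ contains a cycle. By Claim~\ref{cl:collision}, the expected fraction of tangled switches is at most $2d^{-5}$.

Together with Claims~\ref{cl:dense} and~\ref{cl:planted}, this shows that with probability $1-O(d^{-2})$ all lifts are dense, $\beta\ge\alpha-1/(4d)$, and the fraction of tangled switches is at most $1/(16d)$. Fix such a graph $B$, and suppose that the algorithm succeeds on every variant. Then $M_\emptyset$ has at least $h/4$ edges in each lift, so $\alpha\ge1/(2d)$ and $\beta\ge1/(4d)$.

\paragraph{Choosing the switches.}
Exchanging the two darts of a switch changes neither the resulting graph nor the planted edge. Call two darts \emph{partners} if they form an accepted switch that is untangled in both orders. There are $(1-d^{-3})\Lambda^2$ switches, so the number of ordered pairs of partners is at least
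\[
\Bigl(\frac1{4d}-\frac2{16d}\Bigr)(1-d^{-3})\Lambda^2\ge\frac{\Lambda^2}{10d}.
\]
Call a dart \emph{rich} if it has at least $\Lambda/(40d)$ partners. At most $\Lambda^2/(20d)$ of these ordered pairs contain a dart that is not rich. So at least $\Lambda^2/(20d)$ consist of two rich darts, and there are at least $\Lambda/(5\sqrt d)$ rich darts. Some lift $H$ contains at least $h\sqrt d/5$ of them.

From these, discard each dart $(b,c)$ such that $bc\in M_\emptyset$ or $b$ is unmatched in $M_\emptyset$. This removes at most $h+zd=O(h\ln d)$ darts. Then keep at most one dart of each edge. At least $h\sqrt d/12$ darts remain.

For each remaining dart in turn, choose a partner that shares no point with a previously chosen partner. This is possible: fewer than $hd/2$ partners have been chosen, and they exclude at most $2hd^2<\Lambda/(40d)$ darts. Let $\cS$ be the resulting set of switches, each with its first dart in $H$. Then
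\begin{equation}\label{eq:mm}
|\cS|\ge h\sqrt d/12\ge d^{3/2}m/12 .
\end{equation}

\paragraph{The repair system.}
Let two switches clash if they share a point, and set $I_Y=M_Y\cap E(H)$. We check the conditions with $Q=2q\ge2d$.

For (R1), the switches of $\cS$ remove distinct edges of $H$ and share no point outside $H$. So a point lies in at most $d$ sets $P(s)$, and a switch clashes with at most $2d$ switches.

For (R2), a point of $H$ outside $P(Y)$ has the same incident edges in $B_Y$ as in $H$. The condition therefore holds because $M_Y$ is a maximal matching of $B_Y$.

For (R3), no edge is removed or added by two switches of $\cS$, so each probe is changed by at most one switch. If $e$ is an edge of $B_Y$, let $W(e,Y)$ contain the switches that change a probe of the run for $e$ on $B_Y$, together with the switch that removes $e$, if there is one. These are at most $q+1$ switches. If $Y$ has removed $e$, take $W(e,Y)=\emptyset$.

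For (R4), the point $b$ lies on an edge of $I_\emptyset$. It lies on no edge of $I_s$, because the planted edge $ab$ is in $M_{\{s\}}$. So $D_s$ has an edge at $b\in P(s)$. Since $s$ is untangled and $bc\notin M_\emptyset$, the pair $(D_s,P(s))$ is not tangled, and Observation~\ref{obs:tangled} applies.

Theorem~\ref{thm:count} and \eqref{eq:mm} give $d^{3/2}m/12\le1600\,qm\ln d$. Thus $q\ge d^{3/2}/(19200\ln d)$, contrary to the choice of $q$.
\end{proof}

\end{document}
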